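\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\WED}{\operatorname{WED}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\E}{\mathbb E}
\newcommand{\Ot}{\widetilde O}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\Est}{\textnormal{\textsc{Estimate}}}

\title{\bfseries\boldmath Metric Weighted Edit Distance:\\
A $(1+N^{-\delta})$-Approximation in $O(N^{2-\delta})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an absolute constant $\delta>0$, we give a randomized
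$(1+N^{-\delta})$-approximation to edit distance in $O(N^{2-\delta})$ time,
where $N$ is the total input length. It allows arbitrary metric costs and
returns an alignment. Edit distance therefore has a fully polynomial
approximation scheme in truly subquadratic time $O(N^{2-\delta}/\varepsilon)$,
and so does longest common subsequence. Even for unit costs, we know of no
earlier truly subquadratic algorithm with factor $1+1/\log N$.

The main ingredient is a sampling theorem that does not involve strings. In a
graph with $n$ layers and polynomial width, where each edge length is known up
to an additive $1$, all distances can be estimated up to $n^{1-\Omega(1)}$ after
reading only $n^{1-\Omega(1)}$ layers.
\end{abstract}

\section{Introduction}

The edit distance of strings $X$ and $Y$ is the cost of the cheapest way to turn
one into the other by insertions, deletions, and substitutions. In the
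\emph{metric weighted} version, the costs come from a metric $w$ on
$\Sigma\cup\{\bot\}$. Replacing $a$ by $b$ costs $w(a,b)$, and inserting or
deleting $a$ costs $w(a,\bot)$. We denote the optimum by $\WED_w(X,Y)$ and put
$N=|X|+|Y|$. The discrete metric gives the usual unit-cost problem.

Dynamic programming takes $O(N^2)$ time~\cite{WF74,Sel74}. Under the Strong
Exponential Time Hypothesis (SETH), no exact algorithm is \emph{truly
subquadratic}, that is, runs in $O(N^{2-\delta})$ time for a constant
$\delta>0$. This holds for unit costs~\cite{BI18} and for longest common
subsequence (LCS)~\cite{ABV15,BK15}. Some accuracy must therefore be given up.
This paper is about how little.

\paragraph{Approximation algorithms.}
For unit costs, Andoni, Krauthgamer, and Onak~\cite{AKO10} reached a
polylogarithmic factor in $N^{1+\delta}$ time. Chakraborty, Das, Goldenberg,
Kouck\'y, and Saks~\cite{CDGKS20} reached a constant factor in truly
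subquadratic time. Later work lowered the factor to
$3+\varepsilon$~\cite{And20,GRS20} or the time to $N^{1+\delta}$~\cite{AN20}.
Mao and Rubinstein~\cite{MR26} obtained factor $1+\varepsilon$ in
$N^2/2^{\log^{\Omega(1)}N}$ time, and a recent preprint of OpenAI~\cite{Ope26}
obtains it in $N^{1+o(1)}$ expected time for every fixed $\varepsilon$. That
algorithm makes no claim of polynomial dependence on $1/\varepsilon$, and it
reverts to quadratic dynamic programming when $\varepsilon=o(1/\log\log N)$.
These results leave open whether a factor such as $1+1/\log N$ already requires
$N^{2-o(1)}$ time.

For metric costs, Kuszmaul~\cite{Kus19} gave polynomial factors in truly
subquadratic time. Factor $3+\varepsilon$ was achieved by Mader, Tavasoli, and
Wang~\cite{MTW26} and, in $\Ot_\varepsilon(N^{8/5})$ time, by Das, Kipouridis,
and Kociumaka~\cite{DKK26}. Gorbachev~\cite{Gor26} achieved factor $3$ in
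$\Ot(N^{40/21})$ time and asked for a subquadratic approximation scheme.

\subsection*{Our result}

We show that a polynomial saving in time is compatible with an
inverse-polynomial error. We use the model of~\cite{DKK26}: a real RAM with
constant-time arithmetic, comparisons, random bits, and queries to $w$. For unit
costs and LCS a word RAM suffices; see Appendix~\ref{sec:precision}.

\begin{theorem}[Main result]\label{thm:main}
There are an absolute constant $\delta>0$ and a randomized algorithm that, given
strings $X,Y$ of total length $N$ and oracle access to a metric $w$, returns an
alignment of $X$ and $Y$ in $O(N^{2-\delta})$ time. With high probability, its
cost is at most $(1+N^{-\delta})\WED_w(X,Y)$.
\end{theorem}

\begin{corollary}[Fully polynomial schemes]\label{cor:fptas}
There is an absolute constant $\delta>0$ such that, given $0<\varepsilon\le1$,
randomized $O(N^{2-\delta}/\varepsilon)$-time algorithms find, with high
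probability,
\begin{enumerate}
\item an alignment of cost at most $(1+\varepsilon)\WED_w(X,Y)$, for any metric $w$;
\item a common subsequence of at least $1-\varepsilon$ times the maximum length,
over any ordered alphabet.
\end{enumerate}
\end{corollary}

Thus no factor $1+N^{-o(1)}$ is SETH-hard for truly subquadratic time, unless
SETH fails for randomized algorithms. With unit costs, any factor below $1+1/N$
gives the exact answer. Under that hypothesis, the smallest error achievable in
truly subquadratic time is therefore $N^{-\Theta(1)}$. The metric assumption
cannot be dropped, since general costs require $\Omega(N^2)$ queries to $w$ for
any approximation factor~\cite{Gor26}.

Our $\delta$ is tiny, and we do not optimize it. For unit costs and fixed
$\varepsilon$, the algorithm of~\cite{Ope26} is much faster. We leave open
whether an exponent close to $1$ is compatible with polynomial dependence on
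$1/\varepsilon$.

Both results follow from a sampling theorem. A \emph{layered graph} has
\emph{columns} of vertices $V_0,\dots,V_n$, and its $i$th \emph{layer} is a set
of edges from $V_{i-1}$ to $V_i$. Its \emph{width} is $\max_i|V_i|$. Each edge
has a known bound $\bar\ell(e)$ and a hidden length $\ell(e)\ge0$ with
$\bar\ell(e)-1\le\ell(e)\le\bar\ell(e)$. \emph{Reading} a layer reveals the
lengths of all its edges. Let $d$ be the distance under $\ell$.

\begin{theorem}[Distances from few layers]\label{thm:layers}
For every integer $a\ge1$, there are $\delta_a\in(0,1)$ and a randomized
polynomial-time algorithm with the following guarantee. Given a graph with $n$
layers whose width and known bounds are at most $n^a$, it reads
$O(n^{1-\delta_a})$ layers. For every pair $u,v$ at finite distance, it returns
an estimate $U(u,v)$ with $\E|U(u,v)-d(u,v)|=O(n^{1-\delta_a})$.
\end{theorem}

\paragraph{Tools.}
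The reduction from strings uses gap mass and two subroutines
from~\cite{DKK26}, which build on Klein~\cite{Kle05} and
Kuszmaul~\cite{Kus19}. Our slabs are a variant of their rectangle cover.
Sampling a tree of intervals of one string goes back to~\cite{AKO10} and also
underlies~\cite{MR26,Ope26}. Like~\cite{Ope26}, we refine estimates by online
learning, in a recursion whose calls either descend the tree or change a
precision index. Correcting many cheap estimates by a few expensive ones is the
idea of multilevel Monte Carlo~\cite{Gil08}. Our learning step is the
multiplicative weights method~\cite{LW94}, evaluated lazily along sampled
branches, much as in multistage stochastic optimization~\cite{ZJ25}. The random
weights on vertices resemble priority sampling~\cite{DLT07} and the Poisson
functional representation~\cite{LE18}.

\paragraph{Further related work.}
Newman~\cite{New02} showed that oblivious read-once branching programs of
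constant width define properties testable with constantly many queries.
Theorem~\ref{thm:layers} concerns similar graphs, but with polynomial width and
inverse-polynomial precision. A deterministic version of our LCS algorithm would
imply new circuit lower bounds~\cite{AB17,CGLRR19}.

\section{Technical overview}

\subsection{From strings to layers}
Cut $X$ into $n$ pieces and keep $n^{O(1)}$ positions of $Y$. Let layer $i$ hold
the distances from the $i$th piece to the fragments between these positions. One
layer can be computed in $\Ot(N^2/n)$ time. If $n$ is a small power of $N$, all
computation on the graph is negligible, and only the number of layers read
matters.

The difficulty is that a path can adapt to the sample. It may be cheap on the
layers we read and expensive elsewhere. The schemes of~\cite{MR26,Ope26} limit
this freedom by showing that, at most scales, an alignment stays near a
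predictable curve. There are only $O(\log N)$ scales to average over, so this
does not by itself give an inverse-polynomial error. We use no geometry.

\subsection{Removing a little error at every scale}
We group the layers into a $b$-ary tree of blocks, for a large constant $b$.
Estimates carry an index $\sigma$. Lowering $\sigma$ by one makes them more
accurate by an absolute constant factor and more expensive by a factor
$b^{\Omega(1)}$.

A block combines upper estimates of index $\sigma$ from all its children. It
also obtains estimates of index $\sigma-1$ from $b^{3/4}$ children. If the
combined estimate is much too large, then some path would gain a constant
fraction of that error from refining \emph{all} children. We only try to find a
path that gains a $b^{-1/100}$ fraction. Section~\ref{sec:probe} does this from
few layers, provided that the width is polynomial in $b$. The relative error
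then shrinks by a constant factor at each of the $\Theta(\log n)$ heights. This
leaves room to take $\sigma=\Theta(\log n)$.

\subsection{Choosing among many paths}
Two problems remain. The width is polynomial in $n$ rather than in $b$. Also,
each estimate is noisy, so a minimum over many candidates is too low.

We address both by giving vertices random weights that sum to one. Using an
estimate costs a fee proportional to the logarithm of the inverse weights of its
endpoints. The fees pay for a union bound (Section~\ref{sec:safety}). The
weights come from a cheaper estimate of index $\sigma+1$ and are spread over the
nearly optimal vertices.

To see that the fees are affordable, count the vertices on nearly optimal paths,
first for a block and then for its parts. If the count drops by at most
$b^{O(1)}$, then the parts contain vertices of weight $b^{-O(1)}$. This gives
small fees and the required width. Otherwise the count drops sharply. That can
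happen only at a small fraction of the heights, because the count starts at
$n^{O(1)}$. A second index $g$ records the logarithm of the count, and a sharp
drop lowers $g$ and with it the error bound (Section~\ref{sec:accuracy}).

\section{Preliminaries}

\subsection{Notation and conventions}
We write $t_+=\max\{t,0\}$ and $\|Z\|=(\E Z^2)^{1/2}$. The symbol $\log$ denotes
the binary logarithm, and $\Ot$ hides powers of $\log N$. \emph{With high
probability} means with probability at least $1-N^{-c}$ for any fixed $c$.

\subsection{Weighted edit distance and alignments}
The fragment $Z[p\dd q)$ lies between \emph{boundaries} $p\le q$ of a string
$Z$. The \emph{mass} $\mu(Z)$ is the cost of deleting $Z$, and
$\mu_Z(p)=\mu(Z[0\dd p))$. An alignment is a path in the usual
dynamic-programming grid. We use the following known facts.

\begin{lemma}\label{lem:known}
Let $w$ be a metric, and let all strings have length at most $N$.
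\begin{enumerate}
\item \cite{Sel74} $\WED_w$ is a metric. Hence moving an end of a fragment across
mass $\Delta$ changes its distance to any string by at most $\Delta$.
\item \cite[Lemma~3.2]{DKK26}
$|\mu(S)-\mu(T)|\le\WED_w(S,T)\le\mu(S)+\mu(T)$.
\item \cite[Lemma~7.3]{DKK26} After $O((|S|+1)(|T|+1)\log N)$ preprocessing time,
any value $\WED_w(S,T[p\dd q))$ can be found in $O(\log N)$ time.
\item \cite[Lemma~11.1]{DKK26} For distinct nonempty $X,Y$ of total length $N$, a
randomized $O(N\log^2N)$-time algorithm returns $0<D_1\le D_2=O(ND_1)$ such that
$D_1\le\WED_w(X,Y)\le D_2$ with high probability.
\end{enumerate}
\end{lemma}

\subsection{Queries and their lenses}
In a layered graph, write $u\reach v$ if there is a path, possibly empty, from
$u$ to $v$. Such a pair $Q=(u,v)$ is a \emph{query}. Let $\bar d$ be the distance
under $\bar\ell$. A \emph{subquery} of $Q$ is a pair $P=(y,y')$ with
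$u\reach y\reach y'\reach v$. Its \emph{excess} is
\[
 \ex_Q(P)=d(u,y)+d(y,y')+d(y',v)-d(u,v).
\]
For a vertex $z$, put $\ex_Q(z)=\ex_Q((z,z))$. By the triangle inequality, every
subquery $P'$ of $P$ satisfies
\begin{equation}\label{eq:excess}
 \ex_Q(P')\le\ex_Q(P)+\ex_P(P').
\end{equation}
The \emph{lens} $\mathcal L_Q(\tau)$ is the set of vertices $z$ with
$u\reach z\reach v$ and $\ex_Q(z)\le\tau$. It is nonempty for $\tau\ge0$. For a
parameter $W$ fixed later, we call $Q$ \emph{$(\tau,g)$-narrow} if
\[
 |\mathcal L_Q(2^k\tau)|\le W^{g+k}\qquad\text{for every integer }k\ge0.
\]
The definition and~\eqref{eq:excess} give the following rules.

\begin{observation}\label{obs:narrow}
Let $Q$ be $(\tau,g)$-narrow.
\begin{enumerate}
\item $Q$ is $(\tau',g+s)$-narrow for every integer $s\ge0$ and every $\tau'\le2^s\tau$.
\item Every subquery of excess at most $\tau/2$ is $(\tau/2,g)$-narrow.
\item If $\tau'\le\tau/2$ and $|\mathcal L_Q(\tau')|\le W^{g-1}$, then $Q$ is
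$(\tau',g-1)$-narrow.
\end{enumerate}
\end{observation}

A random estimate $U$ of $d(Q)$ is \emph{$\nu$-safe} if
$\E\exp((d(Q)-U)/\nu)\le1$. By Jensen's inequality, it is then safe for every
larger $\nu$. It also satisfies $\E(d(Q)-U)_+\le\nu$.

\section{Detecting a path with positive gain}\label{sec:probe}

This section solves the constant-size problem that arises at each block.

\begin{lemma}[Probe]\label{lem:probe}
Fix $\alpha\ge1$ and $0<\varphi\le1$, and let $b=2^h$, where $h$ is a
sufficiently large multiple of $100$. Consider a known graph with $b$ layers and
width at most $b^\alpha$, with a single source in its first column and a single
reachable sink in its last. Each edge has a hidden gain $G(e)\in[0,1]$. Let
$\Gamma$ be the largest average gain of a source--sink path. There is a
randomized procedure, the \emph{probe}, that returns a value $Z\in[0,1]$ with the
following guarantees:
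\begin{enumerate}
\item It reads at most $b^{1/4}$ layers, chosen independently of the graph and the gains.
\item $\E Z\le\Gamma$.
\item If $\Gamma\ge\varphi$, then $\E Z\ge b^{-1/100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The algorithm.}
Treat parallel edges as one edge with the largest of their gains. Draw
$o\in\{0,\dots,b-1\}$ uniformly. Attach a path of $o$ edges before the source and
a path of $b-o$ edges after the sink, all with zero gain. The columns are now
$0,\dots,2b$, and we consider the dyadic intervals of this range.

Let $I$ be such an interval with $|I|\ge2$ layers and midpoint $m$, and let
$y\reach y'$ lie in its end columns. A vertex $x$ in column $m$ is \emph{valid}
if $y\reach x\reach y'$. A \emph{policy} assigns to every $(I,y,y')$ a
distribution on valid vertices. Running it from $(y,y')$ draws $x$ and recurses
on both halves, which produces a path.

Put $\beta=b^{-1/100}$, and give each edge the payoff $f(e)=\beta+G(e)$. Let
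$\pi_0$ be the uniform policy. For a layer $i$ of $I$, let $S_t(I,y,y';i)$ be the
expected payoff in layer $i$ when $\pi_t$ is run from $(y,y')$. For every $t$ and
$I$, independently draw a uniform layer $i$ of $I$ and define
\[
 \pi_{t+1}(x\mid I,y,y')=\pi_t(x\mid I,y,y')\,
 \frac{S_t(I',z,z';i)}{S_t(I,y,y';i)}.
\]
Here $I'$ is the half of $I$ containing layer $i$, and $(z,z')$ is $(y,x)$ or
$(x,y')$ accordingly. The right-hand side sums to one over $x$.

Let $T$ be the least power of two that is at least $\sqrt h$. Draw
$t\in\{0,\dots,T-1\}$ and one of the $2b$ layers uniformly. Return the expected
gain $Z$ in that layer when $\pi_t$ is run on the whole range. Since a policy
produces paths, $\E Z\le\Gamma$.

\emph{Layers read.}
We evaluate policies only where needed. One update on $I$, for all endpoint
pairs at once, uses one layer and the previous policy on at most $h+1$ intervals.
By induction, $\pi_t$ on one interval needs at most $(h+2)^t$ layers. Thus $Z$
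needs at most $(h+2)^{T+1}\le b^{1/4}$ layers, and the random draws alone
determine them.

\emph{A comparison path.}
Fix a path $p$ of total gain at least $\varphi b$, and let $p_m$ be its vertex in
column $m$. With indices clipped to the range, put
\[
 \Lambda(m,s)=\{x\text{ in column }m:\ p_{m-s}\reach x\reach p_{m+s}\}.
\]
These sets are nonempty and grow with $s$. Let $R$ be the least power of two that
is at least $16(h+1)/\varphi$. For $I$ with midpoint $m$, put
$s_I=\lfloor|I|/R\rfloor$ and call $[m-2s_I,m+2s_I]$ its \emph{margin}. An
interval is \emph{live} if it is not contained in the margin of an ancestor.

Draw a path $q$ from the top down. On a live interval, choose its midpoint vertex
uniformly from $\Lambda(m,s_I)$. On other intervals, use $\pi_0$. To see that
this is well defined, let $I=[l,l']$ be live. If $l$ is the midpoint of an
ancestor $I^*$, then $|I|>2s_{I^*}$, and hence $|I|\ge4s_{I^*}$. So
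$p_{l-s}\reach q_l\reach p_{l+s}$ for an integer $s\le|I|/4$. This also holds for
$l=0$, and likewise for $l'$. Consequently, the set of valid vertices contains
$\Lambda(m,s_I)$ and is contained in $\Lambda(m,|I|)$.

The same observation shows that $q$ agrees with $p$ on every live interval of
length one. Margins cover at most $(h+1)(4/R)\cdot2b\le\varphi b/2$ layers. Thus
the average gain of $q$ over the $2b$ layers is at least $\varphi/4$.

The relative entropy of the choice at $I$ with respect to $\pi_0$ is at most
\[
 K_I=\ln|\Lambda(m,|I|)|-\ln|\Lambda(m,s_I)|.
\]
This is zero in the added columns. An original column is the midpoint of an
interval of a given length $\lambda$ with probability at most $2/\lambda$ over
$o$. For a fixed column, the values $K_I$ over all lengths telescope to at most
$\log R\cdot\ln b^\alpha$. Hence
\begin{equation}\label{eq:kl}
 \E\sum_I\frac{|I|}{2b}K_I\le\frac{b+1}{b}\log R\cdot\ln b^\alpha=O(h\log h).
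\end{equation}

\emph{Comparing the policies with $q$.}
Let $s_t(I,i)$ be $S_t(I,y,y';i)$ with the endpoints taken from $q$. Let
$\pi_t(I)$ be the probability that $\pi_t$ gives to $q_m$ at these endpoints.
Given $o$, the layer drawn for $(t,I)$ is independent of $\pi_t$ and $q$, so
\[
 \E\ln\frac{\pi_{t+1}(I)}{\pi_t(I)}
 =\E\,\frac1{|I|}\sum_{i\text{ in }I}\bigl(\ln s_t(I'_i,i)-\ln s_t(I,i)\bigr),
\]
where $I'_i$ is the half containing $i$. Multiply by $|I|/(2b)$ and sum over $I$.
For each layer $i$, the terms telescope to $\ln f_i-\ln s_t([0,2b],i)$, where
$f_i$ is the payoff of $q$ in that layer. Summing over $t<T$ and averaging over
$o$ gives
\[
 T\Bigl(\E\frac1{2b}\sum_i\ln f_i-\E\ln(\beta+Z)\Bigr)
 =\E\sum_I\frac{|I|}{2b}\ln\frac{\pi_T(I)}{\pi_0(I)}.
\]
Condition on $o$, on $\pi_T$, and on the endpoints of $q$ in $I$. By Gibbs'
inequality, the expectation of $\ln(\pi_T(I)/\pi_0(I))$ is at most the relative
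entropy bounded by $K_I$. So the right-hand side is $O(h\log h)$
by~\eqref{eq:kl}. Finally, $\beta+G\ge\beta^{1-G}$ for $G\in[0,1]$, and Jensen's
inequality yields
\[
 \beta+\E Z\ge\beta^{1-\varphi/4}e^{-O(\sqrt h\log h)}\ge2\beta.\qedhere
\]
\end{proof}

\section{The recursive estimator}\label{sec:estimator}

We now construct the algorithm of Theorem~\ref{thm:layers}. Fix $a$, and let
$b=2^h$ for a sufficiently large multiple $h$ of $100$. Our inequalities between
parameters hold once $b$ is large enough in terms of $a$. In
Sections~\ref{sec:estimator}--\ref{sec:accuracy}, hidden constants depend on
neither $b$ nor $n$. Set
\begin{gather*}
 \gamma=b^{-1/50},\qquad r=1+100\gamma,\qquad \xi=8\gamma,\qquad M=b^{1/5},\\
 W=b^{800(a+2)},\qquad C=2^{21},\qquad \varphi=2^{-16}.
\end{gather*}
By appending copies of the last column joined by zero-length edges, we may assume
that $n=b^L$. A \emph{block of height $j$} is an interval of columns
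$[kb^j,(k+1)b^j]$. For $j\ge1$, it has $b$ children of height $j-1$. For integers
$j,\sigma,g\ge0$, define
\[
 \Phi(j,\sigma,g)=\bigl((1-\gamma)b\bigr)^jC^\sigma r^{2g}.
\]

The procedure $\Est(I,\sigma)$ returns an estimate $U^\sigma_{J,g}(Q)$ for every
block $J\subseteq I$, every $g\ge0$, and every query $Q$ inside $J$.

\begin{proposition}[Guarantees of the estimator]\label{prop:est}
Let $I$ have height $j$, let $Q$ be a query in $I$ spanning $xb^j$ layers, and
put $\Phi=\Phi(j,\sigma,g)$ and $U=U^\sigma_{I,g}(Q)$.
\begin{enumerate}
\item $U$ is $(\Phi/M)$-safe.
\item If $Q$ is $(M\Phi,g)$-narrow, then $\|(U-d(Q))_+\|\le(x+\gamma)\Phi$.
\end{enumerate}
\end{proposition}

\subsection{Base cases and recursive calls}
If $\sigma=0$, the procedure reads all layers of $I$ and returns exact distances.
Let $\sigma\ge1$. Whenever $\Phi(j,\sigma,g)\ge b^j$, the estimate is $\bar d(Q)$.
In both cases Proposition~\ref{prop:est} is immediate, the second because
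$0\le\bar d(Q)-d(Q)\le xb^j$.

If $\Phi(j,\sigma,0)\ge b^j$, then the second case covers all estimates for $I$
and its descendants, and the call reads nothing. Every other call with
$\sigma\ge1$ is \emph{nontrivial}. It has $C^\sigma(1-\gamma)^j<1$, so $j\ge2$
and $\sigma\le j$, and only indices $g\le j$ require work.

A nontrivial call draws the random choices of $\sqrt b$ independent probes
(Lemma~\ref{lem:probe}). It then makes the following calls, all with independent
randomness:
\begin{enumerate}
\item A \emph{base call} $\Est(J_k,\sigma)$ for every child $J_1,\dots,J_b$ of
$I$. These supply the estimates for all proper descendants of $I$.
\item A \emph{guiding call} $\Est(I,\sigma+1)$.
\item A \emph{refining call} $\Est(J_k,\sigma-1)$ for every $k$ such that some
probe reads layer $k$. There are at most $b^{3/4}$ of them.
\end{enumerate}
In the analysis, we imagine that a refining call is made for every child. This
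does not change the output.

It remains to compute $U=U^\sigma_{I,g}(Q)$ for given $g$ and $Q=(u,v)$. We
abbreviate
\[
 \Phi_{i,g'}=\Phi(i,\sigma,g'),\qquad \nu_{i,g'}=\Phi_{i,g'}/M,\qquad
 \tau_{i,g'}=M\Phi_{i,g'},
\]
and drop the subscripts when they are $(j,g)$. Put $F=\Phi_{j-1,g}$ and $H=bF$,
so that $\Phi=(1-\gamma)H$. We only consider vertices $z$ with
$u\reach z\reach v$.

\subsection{Weights, jumps, and routes}
Using the guiding call, set
\[
 \widehat U(z)=U^{\sigma+1}_{I,g+23}(u,z)+U^{\sigma+1}_{I,g+23}(z,v).
\]
Put $\theta=\sqrt M\,\Phi$, and let $\pi$ be the probability distribution with
$\pi(z)\propto2^{-\lfloor\widehat U(z)/\theta\rfloor}$. Let $K$ be the least
power of two that is at least the number of vertices. For each height $1\le i<j$
and each $z$, independently draw $\chi_i(z)$ uniformly from
$\{1/K,2/K,\dots,1\}$, and define
\[
 \omega_i(z)=\min\{1,\pi(z)/\chi_i(z)\}^2,\qquad
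 \Omega_i=\sum_z\omega_i(z),\qquad \psi_i(z)=\omega_i(z)/\Omega_i.
\]
We call $\psi_i(z)$ the \emph{weight} of $z$ at height $i$. A vertex is a
\emph{hub} if $\psi_{j-1}(z)\ge W^{-3}$. There are at most $W^3$ hubs.

A \emph{jump} consists of a block $J\subset I$ of height $1\le i<j$, a query
$(y,y')$ in $J$ with $y\ne y'$, and an index $0\le g'\le g$. Its \emph{price} is
\[
 U^\sigma_{J,g'}(y,y')+\nu_{i,g'}
 \Bigl\lceil\log\frac1{\psi_i(y)\psi_i(y')}\Bigr\rceil,
\]
and the second term is its \emph{fee}. The price of an edge $e$ is
$\bar\ell(e)$. A \emph{route} is a walk made of edges and jumps in which no two
jumps have the same block.

Cheapest routes between all pairs can be found in polynomial time. A
left-to-right dynamic program keeps the current vertex and one bit per height,
which records whether the current block of that height has been used. There are
at most $2^j\le n$ bit patterns.

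\subsection{Itineraries and the output}
An \emph{itinerary} selects, in each child $J_k$, at most one jump with block
$J_k$, index $g$, and hubs as endpoints. It connects $u$, the selected jumps, and
$v$ by cheapest routes. Its price is the total price of these parts. Let $\Pi_0$
be the least price of an itinerary. The \emph{gain} of a selected jump $(y,y')$
is
\[
 \min\Bigl\{1,\ \bigl(U^\sigma_{J_k,g}(y,y')-U^{\sigma-1}_{J_k,g}(y,y')\bigr)_+\big/F\Bigr\}.
\]

Itineraries are the source--sink paths of a graph with $b$ layers. Its vertex
after layer $k<b$ records the end of the last selected jump, or $u$ if there is
none. An edge in layer $k$ either selects nothing, with zero cost and gain, or
selects a jump in $J_k$ and pays for it and the route leading to it. Edges in the
last layer also pay for the route to $v$ and end in one sink. All costs are known
without the refining calls, and $\Pi_0$ is the distance from source to sink.

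Add to each edge's cost the distance from the source to its tail, and subtract
the distance to its head. These reduced costs are nonnegative, and along an
itinerary they sum to its price minus $\Pi_0$. Round them up to multiples of
$\xi F$. An itinerary is \emph{admissible} if its rounded costs sum to at most
$2\xi H$. Then
\begin{equation}\label{eq:admissible}
 \text{price}\le\Pi_0+\xi H\ \Longrightarrow\ \text{admissible}
 \ \Longrightarrow\ \text{price}\le\Pi_0+2\xi H.
\end{equation}
Storing the rounded partial sum in each inner vertex gives a graph whose
source--sink paths are the admissible itineraries. Its width is at most
$(W^3+1)(2b+1)\le W^4$, which is a fixed power of $b$. Reading its $k$th layer
needs only the refining call for $J_k$.

Run the $\sqrt b$ probes on this graph, with the constant $\varphi$. Let
$\widehat\Gamma$ be the average of their values, rounded down to a multiple of
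$1/b$. The procedure returns
\begin{equation}\label{eq:output}
 U=\Bigl(\Pi_0-H\,(\widehat\Gamma-2\xi)_++2\nu\Bigr)_+.
\end{equation}
We write $\Gamma$ for the largest total gain of an admissible itinerary, divided
by $b$.

We prove Proposition~\ref{prop:est} by induction on $j$ and, for fixed $j$, by
downward induction on $\sigma$. So the next two sections assume it for all
recursive calls.

\section{Bounding underestimates}\label{sec:safety}

\begin{proof}[Proof of Proposition~\ref{prop:est}(1)]
Condition on the weights. They are independent of the base and refining calls.

\emph{One height and one index.}
Define the \emph{best price} of a jump to be its price, except when its block is
a child of $I$ and its index is $g$. In that case, use the smaller of the base
and refined estimates, plus the same fee. For a block $J$ of height $i$ and an
index $g'$, let $Z_{J,g'}$ be the largest value of
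$(d(y,y')-\text{best price})_+$ over jumps with this block and index, or zero if
there are none. All estimates involved are $\nu_{i,g'}$-safe. Bounding the maximum
by a sum, we get
\[
 \E\exp(Z_{J,g'}/\nu_{i,g'})\le1+2\sum_{(y,y')}\psi_i(y)\psi_i(y'),
\]
where the sum ranges over these jumps. Each pair $(y,y')$ occurs in at most one
block of height $i$, and different blocks of that height use independent calls.
Hence $Z_{i,g'}=\sum_{J\text{ of height }i}Z_{J,g'}$ satisfies
\begin{equation}\label{eq:type}
 \E\exp(Z_{i,g'}/\nu_{i,g'})\le e^2.
\end{equation}

\emph{All itineraries.}
Put $Z=\sum_{i,g'}Z_{i,g'}$. At most two connecting routes of an itinerary use
layers of a given child. So an itinerary has at most three jumps per block. The
true distances across its edges and jumps sum to at least $d(Q)$. Therefore
\[
 d(Q)\le\text{price}-F\cdot(\text{total gain})+3Z.
\]
Apply this to a cheapest itinerary and to an admissible one attaining $\Gamma$.
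By~\eqref{eq:admissible}, $d(Q)\le\Pi_0-H(\Gamma-2\xi)_++3Z$. Comparing
with~\eqref{eq:output} gives
\begin{equation}\label{eq:under}
 d(Q)-U+2\nu\le\sum_{i,g'}3Z_{i,g'}+H(\widehat\Gamma-\Gamma)_+.
\end{equation}

\emph{Combining the terms.}
Given all recursive estimates, the probes are independent, lie in $[0,1]$, and
have mean at most $\Gamma$. Hoeffding's lemma gives
\[
 \E\exp\bigl(b^{1/4}(\widehat\Gamma-\Gamma)_+\bigr)\le1+e^{1/8}\le e^2.
\]
Together with~\eqref{eq:type}, this shows that each term $Y_k$ on the right
of~\eqref{eq:under} satisfies $\E\exp(Y_k/\nu_k)\le e^2$, with scales $\nu_k$
that sum to
\[
 3\sum_{i<j,\ g'\le g}\nu_{i,g'}+\frac H{b^{1/4}}
 \le\frac{6F}{\gamma M}+\frac H{b^{1/4}}\le\nu.
\]
The terms are nonnegative, so convexity of the exponential gives
$\E\exp(\sum_kY_k/\nu)\le e^2$. By~\eqref{eq:under}, $U$ is $\nu$-safe.
\end{proof}

\section{Bounding overestimates}\label{sec:accuracy}

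Throughout this section, $Q$ is $(\tau,g)$-narrow. We build a cheap route and
then show that the probes remove part of its error. The route is used only in
the analysis.

\subsection{Large sets contain vertices of large weight}

For a nonempty set $S$ of vertices, its \emph{pick at height $i$} is the vertex
minimizing $\chi_i$, with ties broken in a fixed order. The pick does not depend
on any recursive call.

\begin{lemma}[Weight of a pick]\label{lem:pick}
Condition on $\chi_{i'}$ for all $i'>i$. Let $S\subseteq\mathcal L_Q(\Phi)$ be
determined by these values, with $|S|>W^{g'-1}$ for some $0\le g'\le g$. Its pick
$y$ at height $i$ satisfies
\[
 \log\frac1{\psi_i(y)}\le2(g-g'+1)\log W+Y,
 \qquad\text{where } Y\ge0\text{ and }\|Y\|=O(1).
\]
\end{lemma}

\begin{proof}
\emph{The numerator of $\pi$.}
Fix $z\in S$. By Observation~\ref{obs:narrow}, the queries $(u,z)$ and $(z,v)$ are
$(2^{22}\tau,g+23)$-narrow. Since $\Phi(j,\sigma+1,g+23)=Cr^{46}\Phi\le2^{22}\Phi$,
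Proposition~\ref{prop:est}(2) applies to both in the guiding call. Thus
$\|(\widehat U(z)-d(Q))_+\|=O(\Phi)\le\theta$. The pick is independent of that
call, so the same bound holds for $y$.

\emph{The denominator of $\pi$.}
Put $\Xi=\sum_z2^{(d(Q)-\widehat U(z))/\theta}$. Both summands of
$\widehat U(z)$ are $(\theta/2)$-safe. By Cauchy--Schwarz and narrowness,
\[
 \E\,\Xi\le\sum_z2^{-\ex_Q(z)/\theta}
 \le W^g+\sum_{k\ge1}W^{g+k}2^{-2^{k-1}\sqrt M}\le2W^g,
\]
where we used $\tau/\theta=\sqrt M\ge\log W+2$.

\emph{The weight.}
The definition of $\pi$ gives
\[
 \frac{\chi_i(y)}{\pi(y)}\le2\cdot|S|\chi_i(y)\cdot\frac{\Xi}{W^g}\cdot
 W^{g-g'+1}\cdot2^{(\widehat U(y)-d(Q))/\theta}.
\]
We have $\E\chi_i(y)\le1/K+1/(|S|+1)\le2/|S|$. Also $\E\,\Omega_i\le2$, because
$\int_0^1\min\{1,p/t\}^2\,dt\le2p$. So each of $|S|\chi_i(y)$, $\Xi/W^g$, and
$\Omega_i$ has mean at most $2$, and the positive part of its logarithm has norm
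$O(1)$. The claim follows from
$\log(1/\psi_i(y))=\log\Omega_i+2\bigl(\log(\chi_i(y)/\pi(y))\bigr)_+$.
\end{proof}

\subsection{Covering a subquery by a route}

\begin{lemma}[Covering]\label{lem:cover}
Let $0\le i<j$ and $0\le g'\le g$, and put $B=\Phi_{i,g}\,r^{g'-g}$. Condition on
$\chi_{i'}$ for all $i'>i$. Let $P$ be a subquery of $Q$, determined by these
values, that lies in a block $J$ of height $i$, is $(2\tau_{i,g'},g')$-narrow, and
has $\ex_Q(P)\le\Phi-4\tau_{i,g}$.

Then $P$ has a route that uses only jump blocks contained in $J$ and has price at
most $d(P)+A+\rho$, where $A,\rho\ge0$ and $\|A+\rho\|\le(1+2\gamma)B$.
For $i\ge1$, there is moreover an integer $0\le m\le b$, determined by $P$ and
$g'$, with the following properties:
\begin{enumerate}
\item If the route has no jump with block $J$, then $A=0$. Otherwise that jump
$(y,y')$ has index $g'$, and $A=(U^\sigma_{J,g'}(y,y')-d(y,y'))_+$. Its endpoints
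are picks of sets as in Lemma~\ref{lem:pick}. It is $(\tau_{i,g'},g')$-narrow and
spans at most $mb^{i-1}$ layers.
\item $\|\rho\|\le\bigl((1-90\gamma)(1-m/b)+\gamma^2\bigr)B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $B=\Phi_{i,g'}r^{g-g'}\ge\Phi_{i,g'}$. For $i=0$, the query spans at most
one edge, whose price exceeds its length by at most $1\le B$. Let $i\ge1$, and
proceed by induction.

\emph{Thin and thick cells.}
Split a fixed shortest path for $P$ at the boundaries of the children of $J$.
This gives at most $b$ subqueries of positive length, in distinct children, which
we call \emph{cells}. Put $\tau'=2\tau_{i-1,g'}$, so that
$2\tau'\le\tau_{i,g'}$. By Observation~\ref{obs:narrow}(2), every subquery $P'$ of
$P$ with $\ex_P(P')\le2\tau'$ is $(\tau_{i,g'},g')$-narrow. If
$\ex_P(P')\le\tau'$, then~\eqref{eq:excess} also gives
$\ex_Q(P')\le\Phi-4\tau_{i-1,g}$.

A cell $c$ is \emph{thin} if $|\mathcal L_c(\tau')|\le W^{g'-1}$, and
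\emph{thick} otherwise. Lenses are nonempty, so thin cells exist only when
$g'\ge1$. By Observation~\ref{obs:narrow}, a thin cell is
$(2\tau_{i-1,g'-1},g'-1)$-narrow. We can therefore cover it inductively with
index $g'-1$, at an extra price of norm at most
\begin{equation}\label{eq:thin}
 \frac{(1+2\gamma)B}{(1-\gamma)\,b\,r}\le(1-90\gamma)\frac Bb.
\end{equation}
Any subquery of a cell with excess at most $\tau'$ in that cell can be covered
inductively with index $g'$, at an extra price of norm at most $2B/b$.

\emph{The route.}
If there is at most one thick cell, cover all cells in this way and put $m=0$.
Otherwise, let $c$ and $c'$ be the first and last thick cells, and let $m$ be the
number of cells from $c$ to $c'$ inclusive. Let $y$ and $y'$ be the picks at
height $i$ of $\mathcal L_c(\tau')$ and $\mathcal L_{c'}(\tau')$. Both sets lie in
$\mathcal L_Q(\Phi)$ and have more than $W^{g'-1}$ elements.

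Cover the thin cells before $c$, and then the subquery from the start of $c$ to
$y$. Jump from $y$ to $y'$ with block $J$ and index $g'$, omitting the jump if
$y=y'$. Finally, cover the subquery from $y'$ to the end of $c'$, and the thin
cells after $c'$. The inductive calls use distinct children, so the result is a
route.

The true distances of these parts sum to at most $d(P)+2\tau'$. In particular,
$\ex_P((y,y'))\le2\tau'$, which proves property~1.

\emph{The price.}
Let $\rho$ collect all extra price other than $A$. There are at most $b-m$ thin
cells outside the jump, each bounded by~\eqref{eq:thin}. At most two other parts
are covered inductively, and they contribute $4B/b$. The detours through the
picks contribute $2\tau'=O(MB/b)$. With $\Delta=g-g'$, Lemma~\ref{lem:pick} bounds
the norm of the fee by
\[
 \frac{Br^{-\Delta}}M\cdot O\bigl((\Delta+1)\log W\bigr)
 =O\Bigl(\frac{\log W}{\gamma M}\Bigr)B.
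\]
The last three contributions total at most $\gamma^2B$, which proves property~2.

The picks are independent of the base calls. So Proposition~\ref{prop:est}(2)
gives $\|A\|\le(m/b+\gamma)B$. Adding property~2 yields
$\|A+\rho\|\le(1+2\gamma)B$.
\end{proof}

\subsection{Completing the accuracy proof}

\begin{proof}[Proof of Proposition~\ref{prop:est}(2)]
\emph{The comparison itinerary.}
Split a shortest path for $Q$ at the boundaries of the children of $I$. This
gives $x'b$ cells, where $x'\le\min\{1,x+2/b\}$. They have zero excess and are
$(2\tau_{j-1,g},g)$-narrow, and $4\tau_{j-1,g}\le\Phi$. Apply
Lemma~\ref{lem:cover} to each, with $i=j-1$ and $g'=g$, so that $B=F$. Denote the
resulting quantities by $A_k,\rho_k,m_k$, and put
\[
 A=\sum_kA_k,\qquad \rho=\sum_k\rho_k,\qquad \bar x=\frac1{b^2}\sum_km_k,\qquad
 A^*=(\bar x+\gamma x')H.
\]
The numbers $\bar x$ and $A^*$ are not random, and
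\begin{equation}\label{eq:rest}
 \|\rho\|\le\bigl((1-90\gamma)(x'-\bar x)+\gamma^2\bigr)H.
\end{equation}
Concatenate the routes, and select those jumps of height $j-1$ whose endpoints
are both hubs. Replacing the stretches between them by cheapest routes gives an
itinerary of price
\[
 \Pi\le d(Q)+A+\rho.
\]

Condition on all the values $\chi_i(z)$. The variables $A_k$ then come from
different base calls and are independent. They satisfy
$\|A_k\|\le(m_k/b+\gamma)F\le2F$. Hence $A$ has conditional mean at most $A^*$ and
conditional variance at most $4bF^2$, which gives
\begin{equation}\label{eq:fluct}
 \|(A-A^*)_+\|\le2H/\sqrt b.
\end{equation}

\emph{The improvement from the probes.}
Suppose that $\bar x>1/4$. Define $A'_k$ like $A_k$, for the same jump, but with
the refined estimate. Proposition~\ref{prop:est}(2) gives $\E A'_k\le2F/C$.
Consider the following events:
\begin{enumerate}
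\item[(a)] $\sum_kA_k^2\le40bF^2$.
\item[(b)] $\sum_kA'_k\le\varphi H$.
\item[(c)] At most $\varphi b$ of the jumps of height $j-1$ are not selected.
\item[(d)] If $\Gamma\ge\varphi$, then $\widehat\Gamma\ge3\xi$.
\end{enumerate}
Each has probability at least $0.9$. For (a) and (b), use Markov's inequality.
For (c), Lemma~\ref{lem:pick} shows that an endpoint fails to be a hub with
probability $O(1/\log^2W)$, and we use Markov's inequality again. For (d),
condition on all recursive estimates and weights. If $\Gamma\ge\varphi$, the
average of the probes has mean at least $b^{-1/100}$ and standard deviation at
most $b^{-1/4}$, whereas $3\xi=24b^{-1/50}$. Let $\mathcal E$ be the intersection
of the four events, so $\Pr[\mathcal E]\ge1/2$.

Suppose that $\mathcal E$ holds and $A\ge H/8$. Every $t\ge0$ satisfies
$t\le640\min\{t,1\}+t^2/640$. By (a),
\[
 \frac1b\sum_k\min\{A_k/F,1\}\ge\frac1{640}\Bigl(\frac18-\frac{40}{640}\Bigr)
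 \ge3\varphi.
\]
A selected jump has gain at least $\min\{A_k/F,1\}-A'_k/F$. By (b) and (c), our
itinerary has total gain at least $\varphi b$. Either $\Pi_0\le\Pi-\xi H$, or the
itinerary is admissible by~\eqref{eq:admissible}, and then
$\widehat\Gamma\ge3\xi$ by (d). In both cases,
\[
 \Pi_0-H(\widehat\Gamma-2\xi)_+\le\Pi-\xi H\le d(Q)+\rho+A-\xi H.
\]
If instead $A<H/8$, then $A\le A^*-\xi H$ already, because $A^*\ge H/4$. On every
outcome, therefore,
\begin{equation}\label{eq:over}
 (U-d(Q))_+\le2\nu+\rho+(A-A^*)_++\bigl(A^*-\xi H\,\mathbf 1_{\mathcal E}\bigr).
\end{equation}
The last term has second moment at most $(A^*)^2-A^*\xi H/2$. So its norm is at
most $A^*-\xi H/4=A^*-2\gamma H$.

If $\bar x\le1/4$, then~\eqref{eq:over} still holds with
$\mathcal E=\varnothing$, since $\Pi_0\le\Pi$.

\emph{Summing the errors.}
Let $\iota=1$ if $\bar x>1/4$, and $\iota=0$ otherwise.
Combining~\eqref{eq:rest}, \eqref{eq:fluct}, and~\eqref{eq:over} gives
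\[
 \|(U-d(Q))_+\|\le
 \bigl(x'+\gamma x'-90\gamma(x'-\bar x)-2\gamma\iota+2\gamma^2\bigr)H.
\]
On the other hand, $(x+\gamma)\Phi\ge(x'+\gamma-\gamma x'-2\gamma^2)H$. It
suffices to check that
\[
 2x'-90(x'-\bar x)-2\iota\le1-4\gamma.
\]
Recall that $\bar x\le x'\le1$. The inequality is clear if $x'\le1/3$ or
$\iota=1$. In the remaining case, $x'-\bar x\ge1/12$, and the left-hand side is
negative.
\end{proof}

\section{Counting the layers read}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Run $\Est([0,n],\sigma)$ with $\sigma=\lfloor\gamma L/60\rfloor$, and return its
estimates for the index $g=\lceil L/800\rceil$.

\emph{Accuracy.}
The graph has at most $n^{a+2}\le W^g$ vertices, so every query is
$(\tau,g)$-narrow for every $\tau$. Since $\ln C<15$, we have
$C^\sigma\le e^{\gamma L/4}$. Also $r^{2g}\le2e^{\gamma L/4}$. By
Proposition~\ref{prop:est}, every estimate has expected absolute error at most
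\[
 3\Phi(L,\sigma,g)\le6ne^{-\gamma L/2}.
\]

\emph{Layers read.}
Let $R(j,\sigma)$ be the largest number of layers read by a call of height $j$.
Put $z=b^{-1/8}$ and $\lambda=1+4z$. We claim that
$R(j,\sigma)\le b^jz^\sigma\lambda^j$. This is clear in the base cases. For a
nontrivial call, induction gives
\begin{align*}
 R(j,\sigma)&\le R(j,\sigma+1)+bR(j-1,\sigma)+b^{3/4}R(j-1,\sigma-1)\\
 &\le b^jz^\sigma\lambda^{j-1}(z\lambda+1+z)\le b^jz^\sigma\lambda^j.
\end{align*}
At the root, the count is at most
\[
 bn\exp\Bigl(-L\Bigl(\frac{\gamma\ln b}{480}-4b^{-1/8}\Bigr)\Bigr)
 \le bne^{-\gamma L/2},
\]
because $\gamma=b^{-1/50}$ is much larger than $b^{-1/8}$. Both bounds have the
required form with $\delta_a=\gamma/(2\ln b)$.

\emph{Running time.}
The same recursion shows that a call of height $j$ with $\sigma\le L+1$ generates
at most $2^{L+1-\sigma}(8b)^j$ calls. This is polynomial in $n$. Each call does
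polynomial work of its own. All estimates lie in $[0,n^{O(1)}]$, so every floor
and ceiling that we need has a polynomially bounded value and can be found by
comparisons. All random choices are uniform over ranges whose sizes are powers of
two.
\end{proof}

\section{The algorithm for a distance guess}

We return to strings. Let $\delta_3$ be the constant of
Theorem~\ref{thm:layers} for $a=3$, and let $c\ge7$ be an integer such that its
algorithm runs in $O(n^c)$ time. For large $N$, put
\[
 n=\lceil N^{1/c}\rceil\qquad\text{and}\qquad k=\lceil n^{\delta_3/2}\rceil.
\]
Fix a budget $D>0$.

The \emph{greedy $(\lambda,\beta)$-partition} of a string $Z$ repeatedly removes
the longest prefix with at most $\lambda$ characters and mass at most $\beta$. If
that prefix is empty, it removes one character instead. Each piece but the last
either has $\lambda$ characters or, together with its successor, has mass above
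$\beta$. Hence consecutive pieces of total mass at most $\mu$ number at most
\begin{equation}\label{eq:greedy}
 |Z|/\lambda+2\mu/\beta+1.
\end{equation}

\begin{lemma}[Comparing one fragment]\label{lem:fragment}
Let $S$ be a nonempty fragment of $X$ with $\mu(S)\le D/k$, and let $T$ be a
fragment of $Y$ with $\mu(T)\le3D$. In $\Ot(|S|N/k^2+nN)$ time, one can split the
boundaries of $T$ into at most $n^3$ intervals, called clusters, and compute a
number for every pair of clusters. With high probability, for all $p\le q$, the
number for the clusters of $p$ and $q$ is within $O(D/k^3)$ of
$\WED_w(S,T[p\dd q))$.
\end{lemma}

\begin{proof}
\emph{The graph.}
Put $\eta=8D/(kn)$. Take the greedy $(\lceil4|S|/n\rceil,\eta/2)$-partition of
$S$. By~\eqref{eq:greedy}, it has at most $n$ pieces. Add empty pieces to obtain
$S_1,\dots,S_n$. Split the boundaries of $T$ greedily into maximal intervals
spanning mass below $\eta/n$. There are at most $1+3Dn/\eta\le n^3$ such
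clusters. Represent each by its first boundary.

Every column consists of the representatives. For $p\le q$, layer $i$ has an edge
from $p$ to $q$ of length $\WED_w(S_i,T[p\dd q))/\eta$. If $\mu(S_i)\le\eta/2$,
its known bound is $(\mu(S_i)+\mu(T[p\dd q)))/\eta$. By
Lemma~\ref{lem:known}(2), this exceeds the length by at most $1$. Otherwise $S_i$
is a single character, and we compute its layer in advance and use the exact
lengths as bounds. All bounds are at most $n^3$.

\emph{Accuracy.}
Every path in the graph is a concatenation of alignments. Conversely, split an
optimal alignment of $S$ and $T[p\dd q)$ at the ends of the pieces, and move each
split point in $T$ to its representative. By Lemma~\ref{lem:known}(1), this adds
at most $2\eta$. Thus $\eta$ times the distance between the representatives of
$p$ and $q$, in the first and last columns, is within $2\eta$ of
$\WED_w(S,T[p\dd q))$.

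Apply Theorem~\ref{thm:layers} $O(\log N)$ times, take the median for each pair,
and multiply by $\eta$. By Markov's inequality, a Chernoff bound, and a union
bound, all errors are $O(\eta n^{1-\delta_3})=O(D/k^3)$ with high probability.

\emph{Running time.}
By Lemma~\ref{lem:known}(3), a layer takes $\Ot((|S_i|+1)N)$ time, since
$n^6=O(N)$. We read $\Ot(n/k^2)$ layers with $|S_i|\le\lceil4|S|/n\rceil$, and we
precompute at most $n$ single-character layers. The remaining work is
$\Ot(n^c)=\Ot(N)$.
\end{proof}

\begin{theorem}[Approximation from a distance guess]\label{thm:guess}
Given nonempty $X,Y$ and $D>0$, a randomized algorithm returns an alignment in
$\Ot(N^2/k)$ time. If $D\ge\WED_w(X,Y)$, its cost is at most
$\WED_w(X,Y)+O(D/k)$ with high probability.
\end{theorem}

\begin{proof}
\emph{Slabs.}
Call the pieces $X_s=X[x_{s-1}\dd x_s)$ of the greedy
$(\lceil N/k\rceil,D/k)$-partition of $X$ \emph{slabs}, for $s=1,\dots,t$. Let
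$Z_s$ be the interval of boundaries $q$ of $Y$ with
\[
 \mu_X(x_{s-1})-D\le\mu_Y(q)\le\mu_X(x_s)+D.
\]
The slabs with $q\in Z_s$ are consecutive, and all but the first and last have
total mass at most $2D$. By~\eqref{eq:greedy}, there are $O(k)$ of them. Hence
$\sum_s|Z_s|=O(kN)$.

A slab is \emph{long} if it has more than $N/k^2$ characters. There are at most
$k^2$ long slabs. Each has mass at most $D/k$, since it is not a single
character. Apply Lemma~\ref{lem:fragment} to each long slab and the fragment
spanned by its $Z_s$, if $Z_s$ is nonempty. This takes
$\Ot(N^2/k^2+k^2nN)=\Ot(N^2/k)$ time in total.

\emph{Choosing the split points.}
Call $0=q_0\le\dots\le q_t=|Y|$ \emph{feasible} if $q_{s-1},q_s\in Z_s$ for all
$s$. Its \emph{score} is $\sum_s\WED_w(X_s,Y[q_{s-1}\dd q_s))$, with the terms of
long slabs replaced by their estimates. We find a feasible sequence of least
score by dynamic programming over the slabs.

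For a slab that is not long, run the standard recurrence on the grid of $X_s$
against $Z_s$, starting from the values for the previous slab. These grids have
$O(N^2/k)$ vertices in total. For a long slab, the estimate depends only on the
two clusters. The minimum value in each cluster, together with a running minimum
inside the current cluster, gives the transition in $O(N+n^6)$ time.

If no sequence is feasible, return any alignment. Otherwise, optimally align each
$X_s$ with its chosen fragment and concatenate. The fragments are disjoint and
$|X_s|\le\lceil N/k\rceil$, so this takes $O(N^2/k)$ time.

\emph{Accuracy.}
Let $D\ge\WED_w(X,Y)$. The split points of an optimal alignment are feasible, by
Lemma~\ref{lem:known}(2) applied to prefixes. With high probability, the score of
every feasible sequence is within $k^2\cdot O(D/k^3)$ of its true cost. So the
chosen sequence costs at most $\WED_w(X,Y)+O(D/k)$.
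\end{proof}

\section{Choosing the distance budget}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Solve the problem exactly if $N$ is below a constant, if $X=Y$, or if a string is
empty. Otherwise, compute $D_1$ and $D_2$ by Lemma~\ref{lem:known}(4). Apply
Theorem~\ref{thm:guess} to the $O(\log N)$ budgets $D_1,2D_1,4D_1,\dots$, up to
the first one that is at least $D_2$. Return the cheapest alignment found.

With high probability, some budget lies between $\WED_w(X,Y)$ and twice this
value. The result is then a $(1+O(1/k))$-approximation, and the time is
$\Ot(N^2/k)$. Since $k\ge N^{\delta_3/(2c)}$, we may take
$\delta=\delta_3/(4c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fptas}]
Let $\delta'$ be the constant of Theorem~\ref{thm:main}, and put
$\delta=\delta'/2$. If $\varepsilon<N^{-\delta}$, the exact quadratic algorithms
run in $O(N^{2-\delta}/\varepsilon)$ time. Assume that
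$\varepsilon\ge N^{-\delta}$. The first claim is then immediate.

For the second, let $\lambda$ be the LCS length. Hirschberg's
algorithm~\cite{Hir77} finds an LCS in $O(N\lambda+N\log N)$ time. Run it for
$O(N^{2-\delta})$ steps, which suffices if $\lambda\le N^{1-\delta}$. If it does
not finish, use the metric in which gaps cost $1$ and substitutions of distinct
characters cost $2$. An alignment with $\lambda'$ matches costs $N-2\lambda'$. So
Theorem~\ref{thm:main} gives a common subsequence of length at least
$\lambda-N^{1-2\delta}\ge(1-\varepsilon)\lambda$.
\end{proof}

\appendix
\section{Finite-precision implementation}\label{sec:precision}

Suppose that all edit costs are integers bounded by a constant, as for unit costs
and LCS. We may then try the budgets $1,2,4,\dots,O(N)$ directly. The edge lengths
in Lemma~\ref{lem:fragment} and the parameters of Section~\ref{sec:estimator} are
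rationals with a common denominator of $O(\log N)$ bits.

Fees are integer multiples of these parameters, and $\widehat\Gamma$ is a multiple
of $1/b$. By~\eqref{eq:output}, all estimates and prices therefore keep a common
denominator of $O(\log N)$ bits throughout the recursion. The weights and
policies are rationals with $(n\log N)^{O(1)}$ bits. They affect later calls only
through the estimates. Exact arithmetic on a word RAM thus costs an extra factor
$(n\log N)^{O(1)}$ inside Theorem~\ref{thm:layers}, which we absorb by
increasing~$c$.

\section*{Disclosure of AI assistance}
This manuscript was written by an AI model. It has not been refereed or formally
verified.

\begin{thebibliography}{CDGKS20}\small
\bibitem[AB17]{AB17} A.~Abboud and A.~Backurs. Towards hardness of approximation for polynomial time problems. ITCS 2017.
\bibitem[ABV15]{ABV15} A.~Abboud, A.~Backurs, and V.~Vassilevska Williams. Tight hardness results for LCS and other sequence similarity measures. FOCS 2015.
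\bibitem[AKO10]{AKO10} A.~Andoni, R.~Krauthgamer, and K.~Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
\bibitem[AN20]{AN20} A.~Andoni and N.~S.~Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.
\bibitem[And20]{And20} A.~Andoni. Simple constant-factor approximation to edit distance. Manuscript, 2020.
\bibitem[BI18]{BI18} A.~Backurs and P.~Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). \emph{SIAM J. Comput.}, 2018.
\bibitem[BK15]{BK15} K.~Bringmann and M.~K\"unnemann. Quadratic conditional lower bounds for string problems and dynamic time warping. FOCS 2015.
\bibitem[CDGKS20]{CDGKS20} D.~Chakraborty, D.~Das, E.~Goldenberg, M.~Kouck\'y, and M.~Saks. Approximating edit distance within constant factor in truly sub-quadratic time. \emph{J. ACM}, 2020.
\bibitem[CGLRR19]{CGLRR19} L.~Chen, S.~Goldwasser, K.~Lyu, G.~Rothblum, and A.~Rubinstein. Fine-grained complexity meets IP${}={}$PSPACE. SODA 2019.
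\bibitem[DKK26]{DKK26} D.~Das, E.~Kipouridis, and T.~Kociumaka. Metric weighted edit distance: a $(3+\varepsilon)$-approximation in $\Ot_\varepsilon(N^{1.6})$ time. arXiv:2609.20796, 2026.
\bibitem[DLT07]{DLT07} N.~Duffield, C.~Lund, and M.~Thorup. Priority sampling for estimation of arbitrary subset sums. \emph{J. ACM}, 2007.
\bibitem[Gil08]{Gil08} M.~Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.}, 2008.
\bibitem[Gor26]{Gor26} E.~Gorbachev. Factor three approximation for edit distance. arXiv:2610.01311, 2026.
\bibitem[GRS20]{GRS20} E.~Goldenberg, A.~Rubinstein, and B.~Saha. Does preprocessing help in fast sequence comparisons? STOC 2020.
\bibitem[Hir77]{Hir77} D.~Hirschberg. Algorithms for the longest common subsequence problem. \emph{J. ACM}, 1977.
\bibitem[Kle05]{Kle05} P.~Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
\bibitem[Kus19]{Kus19} W.~Kuszmaul. Dynamic time warping in strongly subquadratic time: algorithms for the low-distance regime and approximate evaluation. ICALP 2019.
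\bibitem[LE18]{LE18} C.~T.~Li and A.~El~Gamal. Strong functional representation lemma and applications to coding theorems. \emph{IEEE Trans. Inf. Theory}, 2018.
\bibitem[LW94]{LW94} N.~Littlestone and M.~Warmuth. The weighted majority algorithm. \emph{Inf. Comput.}, 1994.
\bibitem[MR26]{MR26} X.~Mao and A.~Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
\bibitem[MTW26]{MTW26} E.~Mader, B.~Tavasoli, and J.~Wang. A strongly subquadratic $(3+\varepsilon)$-approximation for weighted edit distance over arbitrary metrics. arXiv:2609.14873, 2026.
\bibitem[New02]{New02} I.~Newman. Testing membership in languages that have small width branching programs. \emph{SIAM J. Comput.}, 2002.
\bibitem[Ope26]{Ope26} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, \url{github.com/openai/math}, 2026.
\bibitem[Sel74]{Sel74} P.~Sellers. On the theory and computation of evolutionary distances. \emph{SIAM J. Appl. Math.}, 1974.
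\bibitem[WF74]{WF74} R.~Wagner and M.~Fischer. The string-to-string correction problem. \emph{J. ACM}, 1974.
\bibitem[ZJ25]{ZJ25} J.~Zhang and P.~Jaillet. Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. arXiv:2506.15392, 2025.
\end{thebibliography}

\end{document}
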